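\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\veps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Extended states of the percolation Laplacian\\ on nonamenable groups}
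\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Bernoulli bond percolation on a Cayley graph, at any parameter for which there are infinitely many infinite clusters. We prove that the Laplacian of every infinite cluster has absolutely continuous spectrum in every neighborhood of zero. No smallness of the disorder and no further assumption on the group are needed. It follows that, whenever $p_c<p_u$, the quantum percolation threshold of the Laplacian equals the classical threshold $p_c$. For the adjacency operator, this equality is known to fail on regular trees.
\end{abstract}

\section{Introduction}

Quantum percolation goes back to de Gennes, Lafore and Millot \cite{dGLM}. Its basic question is whether an infinite percolation cluster conducts waves, that is, whether the Laplacian or the adjacency operator of the cluster has absolutely continuous spectrum. The disorder takes only two values, so the usual averaging over a single random variable is not available. Most of the rigorous literature deals with the density of states, see \cite{KM,MS,BSV}.

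To our knowledge, absolutely continuous spectrum has been established for percolation clusters only on trees. After the work of Klein \cite{Klein} and of Aizenman, Sims and Warzel \cite{ASW} on the Anderson model, Bordenave \cite{B} obtained it for the adjacency operator on a regular tree when $p$ is close to $1$. Arras and Bordenave \cite{AB} treated binomial and Poisson trees of large mean degree, and their result applies to the Laplacian too, see \cite{HMT}. In the other direction, Becker and Oltman \cite{BO1} proved that the adjacency operator on a regular tree has no absolutely continuous spectrum slightly above $p_c$. Its expected spectral measure nevertheless has an absolutely continuous part, by a theorem of Bordiga, Cipolloni and Salvi \cite{BCS}. The recent delocalization theorems for a hyperbolic lattice \cite{BO2} and for $\dZ^d$ \cite{OAI1} concern random potentials with a density. For nonamenable graphs other than trees, the regularity of the spectral measures of percolation was raised as an open question by Bordenave, Sen and Vir\'ag \cite[Question 1.11]{BSV}.

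Here we prove that the Laplacian has absolutely continuous spectrum in the whole non-uniqueness phase of an arbitrary Cayley graph.

The rest of this introduction gives the statements and the method. Section \ref{sec:walk} describes the clusters as seen by a random walk. In Section \ref{sec:lyap} we compare a Lyapunov exponent with the entropy of this walk. Section \ref{sec:reg} shows that real boundary values of the resolvent have absolutely continuous laws. Section \ref{sec:res} counts resonances and completes the proofs.

\subsection{Laplacian and spectral measures}

Let $\Gamma$ be the right Cayley graph of an infinite group with respect to a finite symmetric generating set. We write $d$ for its degree and $o$ for the identity. Let $\omega$ be the random subgraph in which the edges are open independently with probability $p$. Its Laplacian acts on $\ell^2(\Gamma)$ by
$$
(L\psi)(x)=\sum_{y:\,xy\in\omega}\big(\psi(x)-\psi(y)\big).
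$$
We have $0\le L\le 2d$, and $L$ is the direct sum of the Laplacians of the clusters. Let $e_x$ be the coordinate vector at $x$ and let $\mu^{e_x}_\omega$ be the spectral measure of $L$ at $e_x$. We denote by $f_x$ the density of its absolutely continuous part, and by $\ell$ the Lebesgue measure.

Let $p_c$ be the threshold for the existence of an infinite cluster, and $p_u$ the threshold for its uniqueness. For $p_c<p<p_u$ there are almost surely infinitely many infinite clusters. This can happen only if $\Gamma$ is nonamenable, see \cite[Chapter 7]{LP}.

\subsection{Extended states in the non-uniqueness phase}

\begin{theorem}\label{th:main}
Assume that $\omega$ has almost surely infinitely many infinite clusters. There is a deterministic Borel set $\Sigma\subset(0,4)$ such that
\begin{enumerate}[(i)]
\item $\ell(\Sigma\cap(0,\veps))>0$ for every $\veps>0$;
\item almost surely, for every vertex $x$ of every infinite cluster, $f_x>0$ almost everywhere on $\Sigma$.
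\end{enumerate}
\end{theorem}

The set $\Sigma$ consists of the energies at which the Lyapunov exponent along the random walk is smaller than the entropy of the walk. Define the quantum percolation threshold of the Laplacian by
$$
p_{\rm ac}=\inf\{p: L\hbox{ has absolutely continuous spectrum with positive probability}\}.
$$

\begin{corollary}\label{cor:main}
If $p_c<p_u$, then $p_{\rm ac}=p_c$. Moreover, the density of states $\dE\mu^{e_o}_\omega$ has a non-zero absolutely continuous part for every $p\in(p_c,p_u)$.
\end{corollary}

Benjamini and Schramm \cite{BS} conjectured that $p_c<p_u$ for all nonamenable $\Gamma$. Hutchcroft \cite{H} proved this for nonamenable hyperbolic groups, and a proof of the full conjecture is given in the recent preprint \cite{OAI2}. With that result, $p_{\rm ac}=p_c$ on every nonamenable Cayley graph. Theorem \ref{th:main} does not depend on it. If the group has infinitely many ends, then $p_u=1$ and the theorem covers all $p\in(p_c,1)$.

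By \cite{BO1}, both the theorem and the equality $p_{\rm ac}=p_c$ are false for the adjacency operator. The property of $L$ that matters is that it annihilates constants. We make no claim about the uniqueness phase, since our proof needs edges that separate two infinite parts of a cluster. We do not exclude singular spectrum either.

\subsection{Method}

We use resonant delocalization, a mechanism found by Aizenman and Warzel \cite{AW} for regular trees and potentials with a density. If the resolvent decays more slowly than the number of available sites grows, then some distant site is in resonance with the origin. The second moment count of resonances and the two-site estimate in Section \ref{sec:res} are adapted from \cite{AW}. The potential theory of the Lyapunov exponent on trees was used in \cite{ASW,B}, and finite pieces attached to an infinite skeleton were treated as a random potential in \cite{B}.

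Three things are missing on a percolation cluster with cycles.

First, there is no free operator to perturb. We compare the Lyapunov exponent with the entropy at small negative energies, where the resolvent is positive, and we pass to positive energies by subharmonicity.

Secondly, there is neither a density nor a recursive distributional equation. We condition on everything except a family of leaves. Exponentially many leaves influence the resolvent at each scale, and this forces its conditional law to be absolutely continuous. On Galton--Watson trees, an absolutely continuous component of the law of a real boundary value was obtained in \cite{BCS}, from the recursive equation and the Fourier decay of stationary measures. An irrational rotation is used there much as in our Lemma \ref{le:resonant}.

Thirdly, the branches of a cluster are not independent. To turn an event of positive probability into one of probability close to $1$, we use the strong ergodicity theorem of Chifan and Ioana \cite{CI}.

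\section{Random walk on the backbone of a cluster}\label{sec:walk}

From now on we assume the hypothesis of Theorem \ref{th:main}. In particular $0<p<1$. Distances are measured inside clusters.

\subsection{Tools from percolation}

Let $\Omega_\infty$ be the event that the cluster of $o$ is infinite. The \emph{cluster relation} on $\Omega_\infty$ identifies $\omega$ with $x^{-1}\omega$ for every $x$ in the cluster of $o$. We use the following results.

\begin{enumerate}[(a)]
\item The cluster relation is ergodic. Almost surely, each infinite cluster is transient and has infinitely many ends (Lyons and Schramm \cite{LS}, see also \cite{GL}).
\item For a Bernoulli action with amenable stabilizers on the index set, an ergodic component of positive measure of a subrelation of the orbit relation is either hyperfinite or strongly ergodic \cite[Theorems 1 and 7, and Section 4.2]{CI}. Strong ergodicity means that asymptotically invariant sets have measures accumulating only at $0$ and $1$.
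\end{enumerate}

The components of a graphing of a hyperfinite measure preserving relation have at most two ends \cite{Adams}. The cluster relation is therefore strongly ergodic. For $U\subset\Omega_\infty$, let $U_R$ be the event that $x^{-1}\omega\in U$ for some $x$ with $\dist(o,x)\le R$.

\begin{lemma}\label{le:expand}
For all $c,\alpha>0$ there is $R$ such that, whenever $U\subset\Omega_\infty$ has probability at least $c$, the set $\Omega_\infty\setminus U_R$ has probability at most $\alpha$.
\end{lemma}

\begin{proof}
Suppose that $U^k$ is a counterexample for $R=k^2$. For some $r\le k^2-k$, the set $U^k_{r+k}\setminus U^k_r$ has probability at most $1/k$. The sets $U_r^k$ are then asymptotically invariant. Their probability is at least $c$, and that of their complement in $\Omega_\infty$ is at least $\alpha$. This contradicts strong ergodicity.
\end{proof}

Call a vertex a \emph{tripod} if it has exactly three open edges and its removal splits its cluster into three infinite components. Tripods exist. Indeed, with positive probability some fixed ball of $\Gamma$ meets three infinite clusters. Close all edges that touch the ball, and then open, among these edges, a minimal tree joining three of the remaining infinite components through the ball.

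\subsection{Switches and gates}

Fix a generator $s_0$ such that, with positive probability, $o$ is a tripod and $\{s_0^{-1},o\}$ is open. A vertex $x$ is \emph{spare} if, apart from the edge $\{x,xs_0\}$, no edge at $x$ is open and at least two edges at $xs_0$ are open. The edge $\{x,xs_0\}$, open or not, is then called a \emph{switch}, and it is \emph{carried} by $xs_0$. A vertex carries at most one switch.

Flipping the switch of a spare vertex $x$ does not change the set of spare vertices. Indeed, the status of a vertex $u\ne x$ could change only if $u=xs_0$ or $us_0=x$. But $xs_0$ has degree at least $2$ and $x$ has degree at most $1$ both before and after the flip, so such a $u$ is never spare.

The \emph{backbone} $H$ is obtained from $\omega$ by closing all switches. It determines the set of switches. Given $H$, their states are independent Bernoulli$(p)$ variables. We write $\bP$ and $\bE$ for probability and expectation over the switches alone.

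A \emph{gate} is a vertex $y$ such that all edges of $H$ at $y$ are bridges and the removal of $y$ from its cluster leaves exactly two infinite components. These two components, together with the switches they carry, are the \emph{branches} of $y$. To orient $y$ is to call one of them the forward branch $B_y^+$ and the other $B_y^-$. The neighbor of $y$ in $B_y^\pm$ is $y^\pm$. Gates in the forward branch of an oriented gate $x$ are always oriented away from $x$. Those at a given distance from $x$ have disjoint forward branches.

All branches are transient, since closing one edge turns a branch into a cluster. A \emph{class} is a set of oriented gates that depends measurably and equivariantly on $H$ and contains $o$ with positive probability. The gates that carry a switch form a class. To see this, take a tripod at $o$ with $\{s_0^{-1},o\}$ open, and close the other edges at $s_0^{-1}$.

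\subsection{Cut times and entropy}

Let $L_H$ be the Laplacian of $H$ and let $p_n(x,y)$ be the kernel of $(1-L_H/d)^n$. From now on, $\dP$ is the joint law of $\omega$, conditioned on $o$ being in an infinite cluster of $H$, and of a two-sided walk $(X_t)_{t\in\dZ}$ with kernel $p_1$ and $X_0=o$. Given $H$, the walk is independent of the switches. The configuration and the trajectory seen from $X_t$ form a stationary reversible process, which is ergodic by (a), see \cite{LS} and \cite[Section 4]{AL}.

We say that $t$ is a \emph{cut time}, and we write $t\in\cC$, if $X_t$ is a gate, $(X_s)_{s<t}$ stays in one of its branches and $(X_s)_{s>t}$ stays in the other. The second one is taken as the forward branch. By transience, if $o$ is a gate, then each of its two orientations occurs in this way with positive probability given $H$. Hence $\varrho=\dP(0\in\cC)>0$. More generally, the cut times at which $X_t$ belongs to a given class have a positive asymptotic frequency.

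Let $\dP^*=\dP(\,\cdot\,|\,0\in\cC)$. This law is invariant under time reversal, and it is invariant and ergodic under the shift to the first positive cut time $T$. Kac's formula gives $\dE^*T=1/\varrho$. Under $\dP^*$, let $\cH$ be the $\sigma$-field generated by $H$ and the orientation of $o$. Given $\cH$, the law of $(X_t)_{t\ge0}$ has a density bounded by some $C_\cH<\infty$ with respect to the law of the unconditioned walk.

By the subadditive ergodic theorem, there is a constant $h\ge0$, the entropy, such that almost surely
\begin{equation}\label{eq:entropy}
\log p_n(o,X_n)=-hn+o(n).
\end{equation}
Let $q_n(x)=\sum_{m\le 2n}p_m(o,x)$. It bounds the probability that the unconditioned walk visits $x$ by time $2n$. Given $H$, the mean of $q_n(X_k)/p_k(o,X_k)$ under $\dP$ is at most $\sum_xq_n(x)=2n+1$. By the Borel--Cantelli lemma, this ratio is at most $n^4$ for all $k\le2n$ when $n$ is large. So for each $\veps>0$, almost surely, the following event holds for all large $n$:
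\begin{equation}\label{eq:W}
\cW_n=\left\{\begin{array}{l}
q_n(X_k)\le e^{-hk+\veps n}\hbox{ for all }0\le k\le2n,\hbox{ and each cut time}\\
\hbox{in }[0,2n]\hbox{ is followed by another within time }\veps n
\end{array}\right\}.
\end{equation}

\section{Resolvent and Lyapunov exponent}\label{sec:lyap}

\subsection{Resolvent identities}

For a finite set $S$ of vertices, let $G^S(x,y;z)$ be the entries of the resolvent of the compression of $L$ to $\ell^2(\Gamma\setminus S)$. We write $G=G^\emptyset$ and we often omit $z$. For real $\lambda$, the argument $\lambda$ stands for $\lambda+i0$. Recall that $\pi f_x(\lambda)=\Im G(x,x;\lambda)$ almost everywhere. Set
$$
F(x,y)=\frac{G(x,y)}{G(x,x)},\qquad g^\pm_y=G^{\{y\}}(y^\pm,y^\pm),
$$
where $y$ is an oriented gate in the second formula.

We need several consequences of Schur's complement formula. Eliminating the branch $B_y^+$ adds the potential $-g_y^+$ at $y$. Eliminating an open switch adds the potential $z/(z-1)$ at the vertex that carries it. For a gate $y$,
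\begin{equation}\label{eq:schur}
G(y,y)^{-1}=a_y-g_y^+-g_y^-,
\end{equation}
where $a_y$ depends only on $H$ and on the finitely many switches of the cluster that lie outside the two branches. Under $\bP$, the three terms on the right are independent. For an oriented gate $x$, a gate $y\in B_x^+$ and a vertex $v\in B_y^+$,
\begin{equation}\label{eq:mult}
F(x,y)=G^{\{x\}}(x^+,y),\qquad F(x,v)=F(x,y)F(y,v).
\end{equation}
In particular, $F(x,y)$ depends only on $B_x^+$. Finally, let $\Im z>0$. From $\Im G^S(x,x)=\Im z\sum_v|G^S(x,v)|^2$ we obtain
\begin{equation}\label{eq:flux}
\Im g_x^+\ge\sum_i|F(x,y_i)|^2\Im g^+_{y_i},\qquad
\Im G(v,v)\ge|G(v,y)|^2\Im g_y^+.
\end{equation}
The first inequality holds for gates $y_i\in B_x^+$ with disjoint forward branches, and the second for $v\notin B_y^+$.

The next lemma is classical, see \cite{Duren}.

\begin{lemma}\label{le:hardy}
There is a universal constant $C$ such that every $\phi(z)=G^S(x,y;z)$ satisfies
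$$
\int_\dR\frac{|\phi(\lambda)|^{3/4}}{1+\lambda^2}\,d\lambda\le C,\qquad
\int_0^4\big|\log|\phi(\lambda)|\big|\,d\lambda\le C\big(1+|\log\phi(-1)|\big).
$$
In the upper half-plane, $\log|\phi|$ is at most the Poisson integral of its boundary values.
\end{lemma}

\begin{proof}
By polarization, $\phi$ is the difference of two Stieltjes transforms $g$ of measures on $[0,\infty)$ of mass at most $1$. In the upper half-plane we have $\cos(3\pi/8)|g|^{3/4}\le\Re\big((-ig)^{3/4}\big)$. So $|\phi|^{3/4}$ has a harmonic majorant whose value at $i$ is bounded. This gives the first and the last claims. On $\dC\setminus[0,\infty)$ we have similarly $|g|^{1/3}\le2\Re(g^{1/3})$. Hence, for the harmonic measure of this domain seen from $-1$, the mean of $\log_+|\phi|$ is bounded and the mean of $\log|\phi|$ is at least $\log\phi(-1)$. This measure has a density bounded below on $(0,4)$, and the second claim follows.
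\end{proof}

If $x$ and $y$ are joined in $\omega\setminus S$ by a path with $k$ vertices, then $G^S(x,y;-s)\ge(d+s)^{-k}$ for $s>0$. By Lemma \ref{le:hardy}, Kac's formula and Fubini's theorem, almost every $\lambda\in(0,4)$ has the following properties. We call such a $\lambda$ \emph{regular}.

\begin{enumerate}
\item[(R1)] The number $\lambda$ is transcendental. Almost surely, all $G^S(x,y;\lambda)$ exist and are finite, and they are non-zero when $x$ and $y$ are connected in $\omega\setminus S$.
\item[(R2)] The variables $\log|F(o,X_T;\lambda)|$ and $\log|G(o,o;\lambda)|$ are integrable under $\dP^*$.
\item[(R3)] Let $K=(3d)^3$. Almost surely, for all large $r$, with $\bP$-probability at least $1-e^{-r}$ we have $|G^{\{o\}}(x,y;\lambda)|\le K^r$ for all $x,y\ne o$ within distance $r$ of $o$.
\end{enumerate}

For (R3), note that the probability that the last bound fails, integrated over $\lambda\in(0,4)$, is $O(d^{2r}K^{-3r/4})=O(e^{-2r})$. Markov's inequality and the Borel--Cantelli lemma then apply.

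\subsection{Lyapunov exponent and entropy}

We define the Lyapunov exponent per unit time by
$$
\gamma(z)=-\varrho\,\dE^*\log|F(o,X_T;z)|.
$$
Let $z$ be negative or regular. By \eqref{eq:mult} and the ergodic theorem, $\dP^*$-almost surely, as $t\to\infty$ in $\cC$,
\begin{equation}\label{eq:birkhoff}
\log|F(o,X_t)|=-\gamma t+o(t),\qquad\log|G(X_t,X_t)|=o(t).
\end{equation}
We also have, almost surely,
\begin{equation}\label{eq:birkhoff1}
\bE\big|\log|F(o,X_t)|+\gamma t\big|=o(t).
\end{equation}
To see this, truncate the increments between successive cut times. Use dominated convergence for the bounded parts, and the ergodic theorem for the $\bE$-means of the absolute values of the remainders.

\begin{proposition}\label{prop:lyap}
For every $\veps>0$, the set of $\lambda\in(0,\veps)$ with $\gamma(\lambda)<h$ has positive Lebesgue measure.
\end{proposition}

\begin{proof}
We first show that, for some $c>0$,
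\begin{equation}\label{eq:linear}
h+cs\le\gamma(-s)\le h+2s,\qquad0<s\le1.
\end{equation}
This is a variant of the equality between entropy and Green speed \cite{BHM}. At $z=-s$, an open switch adds the potential $s/(1+s)\le s$. Hence
$$
G(o,X_t;-s)\ge(L_H+2s)^{-1}(o,X_t)\ge\frac{d^{\,t}}{(d+2s)^{t+1}}\,p_t(o,X_t),
$$
and the upper bound follows from \eqref{eq:entropy} and \eqref{eq:birkhoff}. Next, $\sum_xG(o,x;-s)=1/s$, so the $\dP$-mean of $G(o,X_t;-s)/p_t(o,X_t)$ is at most $1/s$. This ratio is eventually at most $t^2$, and thus $\gamma(-s)\ge h$. Expanding the resolvent in powers of $1-L/d$ gives
$$
G(o,x;-s)\le\Big(\frac{d+s/2}{d+s}\Big)^{\dist(o,x)}G(o,x;-s/2).
$$
The distance from $o$ to $X_t$ is at least the number of cut times in $(0,t]$, which is $\varrho t+o(t)$. Together with $\gamma(-s/2)\ge h$, this proves \eqref{eq:linear}.

Let $u=h-\gamma$. By \eqref{eq:mult}, $u$ satisfies the sub-mean value inequality in $\dC\setminus[0,\infty)$, and $u(\bar z)=u(z)$. By Lemma \ref{le:hardy}, $\int u_+(\lambda)(1+\lambda^2)^{-1}d\lambda$ is finite, and in the upper half-plane $u$ is at most the Poisson integral of its values on $\dR$.

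Suppose that $u\le0$ almost everywhere on $(0,\veps)$. Let $s$ be small and let $|z+s|=s/2$, $\Im z>0$. The complement of $(-1,\veps)$ contributes at most $C\Im z$ to the Poisson integral at $z$. On $(-1,\veps)$ we have $u\le0$. On $(-1,-3s)$ we have $u(\lambda)\le-c|\lambda|$ and $|\lambda-z|\le2|\lambda|$. Therefore
$$
u(z)\le\Im z\,\Big(C-\frac c{4\pi}\log\frac1{3s}\Big).
$$
Averaging over the circle $|z+s|=s/2$, we find that $u(-s)/s\to-\infty$ as $s\to0$. This contradicts the upper bound in \eqref{eq:linear}.
\end{proof}

\subsection{A dichotomy on the real axis}

A regular $\lambda$ is called \emph{insulating} if $\Im g_o^+(\lambda)=0$ almost surely under $\dP^*$.

\begin{lemma}\label{le:dichotomy}
Let $\lambda$ be regular. If $\lambda$ is not insulating, then almost surely $\Im G(x,x;\lambda)>0$ for every $x$ in an infinite cluster. If $\lambda$ is insulating, then almost surely $g_y^\pm$ and $G^S(x,y)$ are real at $\lambda$ whenever $x$, $y$ and the elements of $S$ are gates.
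\end{lemma}

\begin{proof}
In the first case, start the walk at $x$, or at its neighbor if $x$ is spare. By the ergodic theorem there is a cut time $t>0$ with $\Im g^+_{X_t}>0$. We conclude with \eqref{eq:flux} and (R1).

In the second case, $g_y^+$ and $g_y^-$ are real for all gates, because each orientation of a gate has positive probability under $\dP^*$. By \eqref{eq:schur}, $G(y,y)$ is real. The matrix $\Im G$ is positive semidefinite, so it vanishes on pairs of gates. Schur's formula extends this to $G^S$.
\end{proof}

By Proposition \ref{prop:lyap}, the theorem reduces to the following statement.

\begin{theorem}\label{th:criterion}
For almost every insulating $\lambda$, we have $\gamma(\lambda)\ge h$.
\end{theorem}

\section{Regularity of the resolvent on the real axis}\label{sec:reg}

In this section $\lambda$ is a fixed insulating energy with $0<\gamma<h$, where $\gamma=\gamma(\lambda)$. All resolvents are evaluated at $\lambda$.

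\begin{proposition}\label{prop:ac}
Almost surely, for every oriented gate $y$, the law of $g_y^+$ under $\bP$ is absolutely continuous.
\end{proposition}

\subsection{Typical gates}

Let $x$ be an oriented gate. A gate $y\in B_x^+$ is \emph{$(\veps,n)$-typical for $x$} if
$$
\dist(x,y)\le2n\quad\hbox{and}\quad\bE\big|\log|F(x,y)|+\gamma n\big|\le\veps n.
$$
This property does not depend on the states of the switches.

\begin{lemma}\label{le:select}
Let $\cA$ be a class and $0<\veps<h$. Almost surely, for every oriented gate $x$ and all large $n$, there are at least $e^{(h-\veps)n}$ gates of $\cA$ which are $(\veps,n)$-typical for $x$ and have disjoint forward branches.
\end{lemma}

\begin{proof}
It is enough to treat $x=o$ under $\dP^*$. Let $t_n$ be the first cut time after $n$ with $X_{t_n}\in\cA$. Then $t_n=n+o(n)$. By \eqref{eq:W} and \eqref{eq:birkhoff1}, with conditional probability tending to $1$ given $\cH$, the gate $X_{t_n}$ is $(\veps,n)$-typical, $t_n\le 2n$ and $q_n(X_{t_n})\le e^{-(h-\veps/2)n}$. On this event, $X_{t_n}$ takes each value with conditional probability at most $C_\cH e^{-(h-\veps/2)n}$. So it has at least $e^{(h-\veps/2)n}/(2C_\cH)$ possible values. A fraction at least $1/(2n)$ of them are at the same distance from $o$.
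\end{proof}

\subsection{Linear approximation}

Choose $\beta>0$ so small that, with $c=h\beta/4$,
\begin{equation}\label{eq:beta}
6c+6\beta\log K+4\gamma\beta\le1/10.
\end{equation}

We will reveal all but finitely many switches, deciding which ones to reveal from those already seen. The outcome is a \emph{cell} of configurations. In a cell, the hidden switches $b_i\in\{0,1\}$ are independent Bernoulli$(p)$ variables. A real function of the switches is \emph{$(j,\veps)$-linear} on a cell if it can be written there as $x_0+\sum_i\theta_ib_i+\mathcal E$, where $x_0$ and the $\theta_i$ are real constants,
$$
\sum_i|\theta_i|\le e^{(-0.9+\veps)j},\qquad|\mathcal E|\le e^{(-1.5+\veps)j},
$$
and at least $e^{cj}$ indices satisfy $\big|\log|\theta_i|+j\big|\le\veps j$. It is \emph{$(j,\veps)$-linear with probability $q$} if, for some such procedure, this holds on the resulting cell with $\bP$-probability at least $q$.

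\begin{lemma}\label{le:linear1}
Let $0<\veps\le1/100$. Almost surely, for every oriented gate $y$ and all large real $j$, the function $g_y^+$ is $(j,\veps)$-linear with probability $1/2$.
\end{lemma}

\begin{proof}
We may take $y=o$. Let $\veps_1>0$ be small in terms of $\veps,p,\gamma,h$. Put $n_1=\lfloor\beta j\rfloor$ and $n_2=\lfloor j/(2\gamma)\rfloor-n_1$. Let $\cA$ be the set of oriented gates for which, for every $n\ge J$, some gate that carries a switch is $(\veps_1,n)$-typical. By Lemma \ref{le:select}, $\cA$ is a class if $J$ is large. By the same lemma, for large $j$ we can select $N=\lceil e^{2cj}\rceil$ gates $y_i\in\cA$ that are $(\veps_1,n_1)$-typical for $o$ and have disjoint forward branches. For each $i$, select a gate $x_i$ that is $(\veps_1,n_2)$-typical for $y_i$ and carries a switch $b_i$.

Reveal all other switches. By the resolvent identity, opening $b_i$ changes $g_{y_i}^+$ by
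$$
\theta_i'=\frac\lambda{1-\lambda}F^0(y_i,x_i)F^1(y_i,x_i),
$$
where the superscript is the value of $b_i$. Both factors are determined by the revealed switches. Call $i$ good if both have modulus between $e^{-(\gamma+\sqrt{\veps_1})n_2}$ and $e^{-(\gamma-\sqrt{\veps_1})n_2}$. By Markov's inequality, $i$ is bad with probability at most $\sqrt{\veps_1}/(p(1-p))$. Reveal $b_i$ for the bad indices. This defines the cell.

By Markov's inequality and (R3), with probability at least $1/2$ the actual configuration has the following two properties.
\begin{itemize}
\item At least $N/2$ good indices satisfy $\big|\log|F(o,y_i)|+\gamma n_1\big|\le\sqrt{\veps_1}\,n_1$.
\item The entries of $G^{\{o\}}$ within distance $2n_1$ of $o$ are bounded by $K^{2n_1}$.
\end{itemize}
Consider a cell that contains such a configuration, and use that configuration as a reference. Eliminate the branches $B_{y_i}^+$. Any other configuration of the cell differs from the reference by a potential on $\{y_1,\dots,y_N\}$ of size at most
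$$
\theta=\max_{i\ \rm good}|\theta_i'|\le e^{(-1+2\gamma\beta+\veps)j}.
$$
By \eqref{eq:beta}, $NK^{2n_1}\theta\le1/2$ for large $j$. The resolvent expansion gives
$$
g_o^+=x_0+\sum_{i\ \rm good}\theta_ib_i+\mathcal E,\qquad\theta_i=F(o,y_i)^2\theta_i',\qquad|\mathcal E|\le2(NK^{2n_1})^3\theta^2,
$$
where $F(o,y_i)$ is computed in the reference configuration. Also $\sum|\theta_i|\le NK^{4n_1}\theta$. The two required upper bounds now follow from \eqref{eq:beta}. Finally, $2\gamma(n_1+n_2)=j+O(1)$. So if $\veps_1$ is small, at least $N/2\ge e^{cj}$ indices satisfy $\big|\log|\theta_i|+j\big|\le\veps j$.
\end{proof}

The ergodic theorem gives no rate in Lemma \ref{le:linear1}. We obtain one from the independence of disjoint branches under $\bP$.

\begin{lemma}\label{le:linear2}
Let $0<\veps\le1/100$. Almost surely, for every oriented gate $y$ and all large $j$, the function $g_y^+$ is $(j,3\veps)$-linear with probability $1-j^{-1/4}$.
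\end{lemma}

\begin{proof}
Take $y=o$, $n=\lfloor\sqrt j\rfloor$ and $m=\lceil\log_2j\rceil$. If $J$ is large, the oriented gates for which Lemma \ref{le:linear1} holds for all $j\ge J$ form a class. Select $y_1,\dots,y_m$ in this class, $(1,n)$-typical for $o$ and with disjoint forward branches. Run the procedure of Lemma \ref{le:linear1} in each $B^+_{y_i}$. With probability at least $1-2^{-m}$, some $g^+_{y_i}$ is $(j,\veps)$-linear on its cell. Take the first such $i$ and reveal all switches outside $B^+_{y_i}$.

By Markov's inequality and (R3), except with probability $O(mn/j)+e^{-2n}$, the actual configuration satisfies
$$
e^{-\veps j}\le F(o,y_k)^2\le e^{\veps j}\quad\hbox{and}\quad|G^{\{o\}}(y_k,y_k)|\le e^{\veps j}\qquad\hbox{for all }k\le m.
$$
The total probability of failure is $O(j^{-1/2}\log j)$. In a cell that contains such a configuration, use it as a reference. If $g^+_{y_i}$ changes by $\Delta$, then $g_o^+$ changes by
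$$
\frac{F(o,y_i)^2\,\Delta}{1-G^{\{o\}}(y_i,y_i)\,\Delta}.
$$
In the cell we have $|\Delta|\le3e^{(-0.9+\veps)j}$. The change is therefore $F(o,y_i)^2\Delta+O(e^{(-1.8+4\veps)j})$, and $g_o^+$ is $(j,3\veps)$-linear.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ac}]
Let $\nu$ be the law of $g_y^+$ under $\bP$. Take a Schwartz function $\varphi$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\varphi_A(x)=A\varphi(Ax)$ and
$$
\veps=\frac c{100},\qquad j_k=\Big(1+\frac c{20}\Big)^k,\qquad A_k=e^{(1-c/4)j_k},\qquad\psi_k=\varphi_{A_{k+1}}-\varphi_{A_k}.
$$
It suffices to show that $\|\nu*\psi_k\|_1=O(j_k^{-1/4})$. Indeed, $\nu*\varphi_{A_k}$ then converges in $L^1(\dR)$, and its limit is $\nu$.

Write $j=j_k$. For large $k$, the Fourier transform of $\psi_k$ is supported in
$$
e^{(1-c/4)j}\le|t|\le e^{(1-c/8)j}.
$$
Consider a cell on which $g_y^+$ is $(j,3\veps)$-linear, and let $\nu'$ be the law of $x_0+\sum\theta_ib_i$ in this cell. For $t$ in the above range, at least $e^{cj}$ indices satisfy $e^{-(c/4+3\veps)j}\le|t\theta_i|\le1$. Hence $|\widehat{\nu'}(t)|\le\exp(-c'e^{cj/4})$, where $c'>0$ depends only on $p$. Consequently,
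$$
\|\nu'*\psi_k\|_\infty\le Ce^j\exp(-c'e^{cj/4}).
$$
The measure $\nu'$ is supported in $[x_0-1,x_0+1]$, so the integral of $|\nu'*\psi_k|$ outside $[x_0-2,x_0+2]$ is at most $C/A_k$. Replacing $\nu'$ by the law of $g_y^+$ in the cell changes the convolution by at most $\|\psi_k'\|_1\sup|\mathcal E|\le Ce^{-0.4j}$ in $L^1$. By Lemma \ref{le:linear2}, the other cells contribute at most $2\|\varphi\|_1j^{-1/4}$.
\end{proof}

\subsection{Resonant gates}

Let $\rho_y^\pm$ be the density of $g_y^\pm$ under $\bP$, and let $\tilde\rho^\pm_y=\min(\rho_y^\pm,1)$. Let $a_y^0$ be the value of $a_y$ in \eqref{eq:schur} when all switches are closed. For $\kappa>0$, we say that $y$ is \emph{$\kappa$-resonant} if
$$
\bP(a_y=a_y^0)\ge\kappa\quad\hbox{and}\quad\tilde\rho_y^+*\tilde\rho_y^-\ge\kappa\ \hbox{ on }[a_y^0-\kappa,a_y^0+\kappa].
$$

\begin{lemma}\label{le:resonant}
For some $\kappa>0$, the $\kappa$-resonant gates form a class.
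\end{lemma}

\begin{proof}
Suppose that $o$ is a tripod of $\omega$, with components $B_1,B_2,B_3$. Choose measurably an infinite simple path $o,v_1,v_2,\dots$ into $B_3$. For $k\ge2$, define $\omega_k$ by closing all edges at $v_1,\dots,v_k$ except those of the path from $o$ to $v_k$. The law of $\omega_k$ is absolutely continuous with respect to that of $\omega$.

In $\omega_k$, no edge of this path is a switch, and $o$ is a gate with branches $B_1$ and $B_2$. We have $a_o^0=3-\lambda-m_k$, where
$$
m_1=\frac1{1-\lambda},\qquad m_{k+1}=\frac1{2-\lambda-m_k}.
$$
Since $\lambda\in(0,4)$ is transcendental, this M\"obius map is conjugate to an irrational rotation. So the sequence $(m_k)$ is dense in $\dR$.

The switches of $B_1$ and $B_2$ in $\omega_k$ are those in $\omega$, together with finitely many new ones, which are closed. Let $\nu_1,\nu_2$ be the laws of $g_o^+,g_o^-$ in $\omega_k$, given its backbone and given that the new switches are closed. They depend on $\omega$ but not on $k$. By Proposition \ref{prop:ac} they have densities $\rho_1,\rho_2$. In $\omega_k$, the functions $\tilde\rho^+_o$ and $\tilde\rho_o^-$ dominate positive multiples of $\min(\rho_1,1)$ and $\min(\rho_2,1)$. The convolution of these last two functions is continuous and non-zero, so it is positive near $3-\lambda-m_k$ for some $k\geq2$. Thus, for almost every such $\omega$, the gate $o$ is $\kappa$-resonant in $\omega_k$ for some $k$ and some rational $\kappa>0$. One pair $(k,\kappa)$ occurs with positive probability.
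\end{proof}

\section{Resonances and extended states}\label{sec:res}

For an oriented gate $y$ and $\eta>0$, put
$$
Y_y^\pm=\Im g_y^\pm(\lambda+i\eta),\qquad Y_y=\min(Y_y^+,Y_y^-).
$$
Other resolvents are still evaluated at $\lambda$, unless stated otherwise.

\subsection{Counting resonances}

\begin{lemma}\label{le:count}
For almost every insulating $\lambda$ with $\gamma(\lambda)<h$, there are $\alpha,c_0>0$ with the following property. For every $M$ there is $n$ such that, if $\eta,\xi>0$ and $\dP^*(Y_o^+<\xi)\le\alpha$, then
$$
\dP^*\big(\bP(\mathcal D)\ge c_0\big)\ge4/5.
$$
Here $\mathcal D$ is the event that there are gates $y_i\in B_o^+$ within distance $2n$ of $o$, with disjoint forward branches, such that $Y^+_{y_i}\ge\xi$ for all $i$ and $\sum_i|F(o,y_i)|^2\ge M$.
\end{lemma}

\begin{proof}
Let $\veps>0$ be a small rational number, $I=[n,(1+\veps)n]\cap\dZ$, and
$$
Q=\frac1{|I|}\sum_{t\in I}\dP^*\big(t\in\cC,\ Y^+_{X_t}<\xi\,\big|\,\cH\big).
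$$
By stationarity of $\dP$, we have $\dE^*Q\le\dP^*(Y_o^+<\xi)\le\alpha$. So $Q\le10\alpha$ with probability at least $9/10$. It suffices to show that, for almost every $\cH$ and all $n\ge n_0(\cH,M)$, the inequality $Q\le10\alpha$ implies $\bP(\mathcal D)\ge c_0$. The threshold $n_0$ and the terms $o(1)$ below do not depend on $\eta$ or $\xi$. In exponents, $C$ depends only on $\gamma$ and $h$.

\medskip
\noindent\emph{The case $2\gamma<h$.} Take $\alpha=\varrho/40$. Let $W_t$ be the indicator of the event that $\cW_n$ holds, $t\in\cC$, $|F(o,X_t)|\ge e^{-\gamma t-\veps n}$ and $Y^+_{X_t}\ge\xi$. The variable
$$
Z=\frac1{|I|}\sum_{t\in I}\dE^*[W_t\,|\,\cH,\omega]
$$
lies in $[0,1]$. By \eqref{eq:birkhoff}, $\bE Z\ge\varrho-o(1)-Q\ge\varrho/2$. Hence $\bP(Z\ge\varrho/4)\ge\varrho/4$. When $Z\ge\varrho/4$, it follows from \eqref{eq:W} that at least $\varrho e^{(h-\veps)n}/(4C_\cH)$ gates contribute to $Z$. Keep those at the most frequent distance from $o$. They satisfy $\sum|F(o,y_i)|^2\ge e^{(h-2\gamma-C\veps)n}\ge M$ for large $n$.

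\medskip
In the remaining case we have $0<\gamma<h$, and Section \ref{sec:reg} applies. Choose
$$
\gamma<a<\min(h,3\gamma/2),\qquad\delta=e^{-an},
$$
and take $\veps$ small compared with the gaps in these inequalities. Take $\kappa$ from Lemma \ref{le:resonant}, and set $\varrho'=\dP(0\in\cC,\ o\hbox{ is }\kappa\hbox{-resonant})$ and $\alpha=\kappa^2\varrho'/40$.

\medskip
\noindent\emph{Step one: definition of a resonance.} For two gates $x,y$ of the cluster, write
\begin{equation}\label{eq:two}
\begin{pmatrix}G(x,x)&G(x,y)\\G(x,y)&G(y,y)\end{pmatrix}^{-1}
=\begin{pmatrix}u(x,y)&-\tau(x,y)\\-\tau(x,y)&u(y,x)\end{pmatrix}.
\end{equation}
The inverse exists by (R1), and its entries are real. By Schur's formula, $\tau(x,y)$ depends only on the part of the cluster between $x$ and $y$. If $x\in B_y^-$, the only entry on the right that depends on $B_y^+$ is $u(y,x)$, through an additive term $-g_y^+$.

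For $t\in I\cap\cC$ and $y=X_t$, let $\cI_t$ be the event that
\begin{gather}
|\tau(o,y)|\ge e^{-\gamma t-\veps n},\qquad|u(o,y)|\ge e^{-\veps n},\nonumber\\
|\tau(X_s,y)|\le e^{-\gamma(t-s)+\veps n}\quad\hbox{for all }s\in\cC\cap[0,t-\veps n].\label{eq:tau}
\end{gather}
This event does not depend on the switches in $B_y^+$. By \eqref{eq:mult} and \eqref{eq:birkhoff}, we have $\log|G(X_s,X_t)|=-\gamma(t-s)+o(n)$, uniformly over cut times $0\le s\le t\le2n$. Since $\gamma>0$, the determinant in \eqref{eq:two} for the pair $(X_s,X_t)$ has modulus $e^{o(n)}$ when $t-s\ge\veps n$. So almost surely, for large $n$, $\cI_t$ holds for all $t\in I\cap\cC$.

Let $w_y^\pm=\min(1,1/\rho_y^\pm(g_y^\pm))$. Weighting by $w_y^\pm$ turns the density of $g_y^\pm$ into $\tilde\rho_y^\pm$. Define $W_t=w_y^+w_y^-$ if
$$
t\in\cC,\quad y=X_t\hbox{ is }\kappa\hbox{-resonant},\quad\cW_n\hbox{ and }\cI_t\hbox{ hold},\quad|G(y,y)^{-1}|\le\delta,\quad Y_y^+\ge\xi,
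$$
and $W_t=0$ otherwise. Put
$$
Z=\frac1{2\delta|I|}\sum_{t\in I}\dE^*[W_t\,|\,\cH,\omega].
$$
From \eqref{eq:two},
$$
G(y,y)^{-1}=u(y,o)-\frac{\tau(o,y)^2}{u(o,y)},\qquad F(o,y)=\frac{\tau(o,y)}{u(y,o)}.
$$
If $W_t>0$, then $\tau(o,y)^2/|u(o,y)|\le e^{-2\gamma n+3\veps n}\le\delta$. Hence $|u(y,o)|\le2\delta$ and $|F(o,y)|\ge e^{(a-\gamma-C\veps)n}/2$. For large $n$, the event $Z>0$ therefore implies $\mathcal D$.

\medskip
\noindent\emph{Step two: first moment.} Fix a trajectory in $\cW_n$ such that $t\in\cC$ and $y=X_t$ is $\kappa$-resonant. If $\delta\le\kappa$, then \eqref{eq:schur} gives
$$
\bE\big[w_y^+w_y^-\IND_{\{|G(y,y)^{-1}|\le\delta\}}\big]\ge2\kappa^2\delta.
$$
The contribution of the complement of $\cI_t$ to this mean is at most $2\delta\,\bP(\cI_t^c)$, as one sees by integrating first over $g_y^+$. The contribution of $\{Y_y^+<\xi\}$ is at most $2\delta\,\bP(Y_y^+<\xi)$, by integrating first over $g_y^-$. By the ergodic theorem, for large $n$,
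\begin{equation}\label{eq:first}
\bE Z\ge\kappa^2\varrho'-o(1)-Q\ge\kappa^2\varrho'/2.
\end{equation}

\medskip
\noindent\emph{Step three: second moment.} Let $X$ and $X'$ be two walks that are independent given $\cH$. Let $\langle\cdot\rangle$ denote the mean over both walks and the switches, given $\cH$. We show that, for large $n$ and all $t,t'\in I$,
\begin{equation}\label{eq:second}
\langle W_tW'_{t'}\rangle\le12\delta^2.
\end{equation}

We may restrict to the event that both walks satisfy $\cW_n$ and that $t,t'$ are cut times of $X,X'$ respectively. Put $y=X_t$ and $y'=X'_{t'}$. Let $r$ be the last cut time of $X$ in $[0,t]$ such that $X'$ visits $X_r$ during $[0,2n]$. Define $r'$ symmetrically. Let $\chi_k$ be the indicator that the above restrictions hold and $\max(r,r')=k$. By \eqref{eq:W},
\begin{equation}\label{eq:overlap}
\langle\chi_k\rangle\le2C_\cH e^{-hk+\veps n}.
\end{equation}
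We always have $\bE[W_tW'_{t'}]\le\bE W_t\le2\delta$. Since $a<h$, the values $k>(1-2\veps)n$ contribute $o(\delta^2)$ to \eqref{eq:second}.

Now let $\chi_k=1$ with $k\le(1-2\veps)n$. Let $v=X_s$, where $s$ is the first cut time of $X$ after $r$, and define $v'$ symmetrically. Then $s\le k+\veps n\le t-\veps n$. During $[0,2n]$, the walk $X'$ does not visit $v$ and the walk $X$ does not visit $v'$. So $v$ and $v'$ have disjoint forward branches, which contain $y$ and $y'$ respectively. Hence
$$
\tau(y,y')=\tau(v,y)\,\tau(v',y')\,\tilde G,\qquad\tilde G=G^{\{y,y'\}}(v,v').
$$
If $W_tW'_{t'}>0$, then \eqref{eq:tau} gives
\begin{equation}\label{eq:tunnel}
|\tau(y,y')|\le e^{-2\gamma(n-k)+C\veps n}|\tilde G|.
\end{equation}
Neither side of \eqref{eq:tunnel} depends on the switches in $B_y^+$ or $B_{y'}^+$.

We integrate over these switches. Write $\tau=\tau(y,y')$, $u=u(y,y')$ and $u'=u(y',y)$. After weighting by $w_y^+w_{y'}^+$, the law of $(u,u')$ is a product of two measures with densities and masses at most $1$. The two resonance conditions read
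$$
|u-\tau^2/u'|\le\delta,\qquad|u'-\tau^2/u|\le\delta.
$$
For fixed $u'$, the first one confines $u$ to an interval of length $2\delta$. If moreover $|u'|\le|u|$, it gives $u'^2\le\tau^2+\delta|u'|$, and so $|u'|\le|\tau|+\delta$. The case $|u|\le|u'|$ is symmetric. The weighted probability of the two conditions is thus at most
$$
\min\big(2\delta,\ 8\delta(\delta+|\tau|)\big)\le8\delta^2+8\delta|\tau|^{3/4}.
$$
With \eqref{eq:tunnel}, we obtain
\begin{equation}\label{eq:sum}
\langle W_tW'_{t'}\rangle\le(8+o(1))\delta^2+8\delta\sum_{k\le(1-2\veps)n}e^{-\frac32\gamma(n-k)+C\veps n}\big\langle\chi_k|\tilde G|^{3/4}\big\rangle.
\end{equation}

The indicator $\chi_k$ and the vertices $y,y',v,v'$ are defined without reference to $\lambda$. By Lemma \ref{le:hardy} and \eqref{eq:overlap}, for fixed $\cH$,
$$
\int_0^4\ \sum_{t,t'\in I}\ \sum_{k\le(1-2\veps)n}e^{hk-\veps n}\big\langle\chi_k|\tilde G(\lambda)|^{3/4}\big\rangle\,d\lambda=O(n^3).
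$$
We apply the Borel--Cantelli lemma and Fubini's theorem. For $\lambda$ outside a null set, for all rational $\veps$ and almost every $\cH$, the integrand is at most $n^5$ for all large $n$. This null set is the one excluded in the statement. The sum in \eqref{eq:sum} is then at most $n^5e^{-\min(h,3\gamma/2)n+C\veps n}=o(\delta)$, and \eqref{eq:second} follows.

Thus $\bE Z^2\le3$. By \eqref{eq:first} and the Cauchy--Schwarz inequality, $\bP(Z>0)\ge(\kappa^2\varrho')^2/12$.
\end{proof}

\begin{corollary}\label{cor:amplify}
Let $\lambda$ and $\alpha$ be as in Lemma \ref{le:count}. There is $c_1>0$ such that for every $M$, all $\eta\le\eta_0(M)$ and all $\xi>0$,
$$
\dP^*(Y_o<\xi)\le\alpha\quad\Longrightarrow\quad\dP^*(Y_o\ge M\xi)\ge c_1.
$$
\end{corollary}

\begin{proof}
Apply Lemma \ref{le:count} with $2M$ in place of $M$. By (R1), with probability tending to $1$ as $\eta\to0$, we have $|F(o,y;\lambda+i\eta)|^2\ge|F(o,y;\lambda)|^2/2$ for all $y\in B_o^+$ within distance $2n$ of $o$. By \eqref{eq:flux} and Markov's inequality, for small $\eta$ we get $\bP(Y_o^+\ge M\xi)\ge c_0/2$ with $\dP^*$-probability at least $3/4$. By time reversal, the same holds for $Y_o^-$. These two variables are independent under $\bP$, so we may take $c_1=c_0^2/8$.
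\end{proof}

\subsection{Proofs of Theorem \ref{th:criterion}, Theorem \ref{th:main} and Corollary \ref{cor:main}}

\begin{proof}[Proof of Theorem \ref{th:criterion}]
If the theorem fails, there is a $\lambda$ to which Corollary \ref{cor:amplify} applies. We fix $R$, $n$, $M$ and $\eta$, in this order.

By Lemma \ref{le:expand}, there is $R$ such that $\dP(U)\ge c_1\varrho$ implies $\dP(U_R)\ge1-\alpha\varrho/8$. By transience, there is $n$ with $\dP^*(\dist(o,X_n)\le R)\le\alpha/8$. By (R1), there is $M$ such that, for all small $\eta$,
\begin{equation}\label{eq:lower}
|F(o,y;\lambda+i\eta)|^2\ge2/M\quad\hbox{for all gates }y\in B_o^+\hbox{ with }\dist(o,y)\le n+R
\end{equation}
holds with $\dP^*$-probability at least $1-\alpha/4$. Fix such an $\eta$ with $\eta\le\eta_0(M)$. We claim that, for every $\xi>0$,
\begin{equation}\label{eq:double}
\dP^*(Y_o<\xi)\le\alpha\quad\Longrightarrow\quad\dP^*(Y_o<2\xi)\le\alpha.
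\end{equation}

Assume the left-hand side. Let $U$ be the event that $o$ is a gate and $Y_o\ge M\xi$. It depends only on $\omega$, and $\dP(U)\ge c_1\varrho$ by Corollary \ref{cor:amplify}. By stationarity, with $\dP^*$-probability at least $1-\alpha/8$ there is a gate $y$ within distance $R$ of $X_n$ with $Y_y\ge M\xi$. If $\dist(o,X_n)>R$, this gate lies in $B_o^+$. If \eqref{eq:lower} holds as well, then \eqref{eq:flux} gives $Y_o^+\ge2\xi$. Therefore $\dP^*(Y_o^+<2\xi)\le\alpha/2$. By time reversal the same bound holds for $Y_o^-$, and \eqref{eq:double} follows.

Since $Y_o>0$, the left-hand side of \eqref{eq:double} holds for some $\xi>0$. By iteration it holds for arbitrarily large $\xi$. This is impossible, because $Y_o\le1/\eta$ and $\alpha<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\Sigma$ be the set of regular $\lambda$ with $\gamma(\lambda)<h$. Statement (i) is Proposition \ref{prop:lyap}. By Theorem \ref{th:criterion}, almost no $\lambda\in\Sigma$ is insulating. By Lemma \ref{le:dichotomy} and Fubini's theorem, almost surely, $\Im G(x,x;\lambda)>0$ for almost every $\lambda\in\Sigma$ and all $x$ in infinite clusters. This is statement (ii).
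\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
If $p<p_c$, all clusters are finite and $L$ has pure point spectrum. If $p_c<p<p_u$, Theorem \ref{th:main} applies. Hence $p_{\rm ac}=p_c$. For $p\in(p_c,p_u)$, the density of states dominates the measure whose density is the mean of $f_o$, and this mean is positive almost everywhere on $\Sigma$.
\end{proof}

\end{document}
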